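\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}

\title[Uniqueness of tangent flows for mean convex immersions]{A logarithmic {\L}ojasiewicz inequality and uniqueness of tangent flows for mean convex immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the mean curvature flow of any closed, mean convex, immersed hypersurface has a unique tangent flow at every point of its first singular time. We do not assume embeddedness, multiplicity one or a type I bound. The rescaled flow converges smoothly, at an explicit rate, to a finite union of hyperplanes, round spheres and cylinders, and Abresch--Langer cylinders. The main new tools are a sheeting theorem valid at any multiplicity, and a {\L}ojasiewicz inequality with exponent one and a logarithmic gain.
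\end{abstract}
\maketitle

\section{Introduction}

An immersed hypersurface $\Sigma^n\subset\R^{n+1}$ with unit normal $\nu$ and mean curvature $H$ is called a shrinker if
\begin{equation}
\phi:=\tfrac12\langle x,\nu\rangle-H=0.
\end{equation}
Shrinkers describe the singularities of the mean curvature flow (MCF) $\partial_tx=-H\nu$. If $M_t$ is a closed MCF with maximal time $T$, and $x_0\in\R^{n+1}$, then the hypersurfaces
\begin{equation}\label{eq:rescaled}
\Sigma_\tau=e^{\tau/2}\,(M_{T-e^{-\tau}}-x_0)
\end{equation}
move with normal speed $\phi$. Their subsequential limits as $\tau\to\infty$ are weak shrinkers, the tangent flows at $(x_0,T)$. A central problem is to show that the limit does not depend on the subsequence.

For \emph{embedded} flows with $H>0$ this was solved by Colding and Minicozzi \cite{CM15}, following White's proof \cite{W00,W03} that the tangent flows are round cylinders of multiplicity one. For \emph{immersed} flows with $H>0$ the Abresch--Langer cylinders \cite{AL} also occur. Zhu \cite{Z} proved their uniqueness at type I singularities of multiplicity one. Those hypotheses exclude the most basic immersed singularity, the collapse of a loop to a cusp, which has type II and is modelled on a double hyperplane.

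We solve the problem for all mean convex immersions.

\begin{theorem}[Uniqueness of tangent flows]\label{thm:main}
Let $M_t^n\subset\R^{n+1}$, $n\ge2$, $t\in[0,T)$, be a maximal MCF of closed immersed hypersurfaces with $H>0$, and let $x_0\in\R^{n+1}$. As $\tau\to\infty$, the immersions $\Sigma_\tau$ converge locally smoothly to a properly immersed shrinker $\Sigma_\infty$. It has finitely many components, and each is a rotation of one of the following:
\begin{enumerate}
\item the hyperplane $\R^n$;
\item $\Sph^k_{\sqrt{2k}}\times\R^{n-k}$, where $2\le k\le n$;
\item $\mathring\Gamma\times\R^{n-1}$, where $\mathring\Gamma$ is a finite cover of $\Sph^1_{\sqrt2}$ or of an Abresch--Langer curve.
\end{enumerate}
On each ball, and for each $l$, the $C^l$ distance from $\Sigma_\tau$ to $\Sigma_\infty$ is $O(1/\log\tau)$.
\end{theorem}

The components are those of the abstract manifold, so their images may cross or coincide. Let
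\[
F(\Sigma)=\int_\Sigma\rho,\qquad \rho=(4\pi)^{-n/2}e^{-|x|^2/4},
\]
and let $\Theta=\lim F(\Sigma_\tau)$ be the Gaussian density. Theorem \ref{thm:main} rests on the following inequality.

\begin{theorem}[Logarithmic {\L}ojasiewicz inequality]\label{thm:loj}
In the setting of Theorem \ref{thm:main}, define $\gamma=\gamma(\tau)>0$ by
\begin{equation}\label{eq:gamma}
\gamma^2=F(\Sigma_{\tau-1})-F(\Sigma_{\tau+1})+\tau^{-4}.
\end{equation}
There is a constant $C$ such that for all large $\tau$,
\[
F(\Sigma_{\tau+1})-\Theta\le \frac{C\gamma}{|\log\gamma|^{2}}.
\]
\end{theorem}

The inequalities of \cite{CM15,Z} have a power $\gamma^{1+c}$ on the right. We do not expect such a power here, for the reason given in Section \ref{sec:folds}. The squared logarithm is still enough to give the rescaled flow finite length.

Brakke's regularity theorem does not apply at higher multiplicity. We replace it by the next result. Its convexity hypothesis holds at all small scales of a mean convex flow, by Huisken and Sinestrari \cite{HS}.

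\begin{theorem}[Sheeting]\label{thm:sheet}
Given $n\ge2$ and $\Lambda$, there are $\epsilon>0$ and $C$ with the following property. Let $M_t$, $|t|<1$, be a smooth MCF, properly immersed in $B_1\subset\R^{n+1}$, with $H\ge0$ and area at most $\Lambda$. If its second fundamental form satisfies $A\ge-\epsilon(H+1)$, and
\[
\int_{-1}^1\int_{M_t}H^2\le\epsilon,
\]
then $|A|\le C$ at each point of $M_0$ lying over the origin.
\end{theorem}

\subsection{Background}

Uniqueness of tangent flows is known for closed shrinkers \cite{Sc}, round cylinders \cite{CM15}, asymptotically conical shrinkers \cite{CS,LZ} and simply non-integrable cylinders \cite{Z}. A second proof for Abresch--Langer cylinders is in \cite{Z2}. Recent preprints treat embedded surfaces in $\R^3$ at the first singular time \cite{OAI}, and certain minimal cones and their cylinders \cite{FH}. In all of these results the tangent flow has multiplicity one. Higher multiplicity has been handled for ancient plane curves in \cite{CSSZ}.

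For mean convex immersions, Huisken \cite{Hu90,Hu93} classified the blowups at type I singularities, and Huisken--Sinestrari \cite{HS} proved that blowups at the curvature scale are convex. White's sheeting theorem \cite{W00} is the embedded predecessor of Theorem \ref{thm:sheet}. To our knowledge, neither the smooth convergence nor the uniqueness in Theorem \ref{thm:main} was known for immersions without a type I bound.

Our results concern the smooth flow up to its first singular time. We do not settle uniqueness for cylinders over shrinkers that are not mean convex.

\subsection{Folds and the logarithmic gain}\label{sec:folds}

The following picture explains the form of Theorem \ref{thm:loj}; it is not used in the proofs. When a loop of a plane curve collapses, the rescaled curve consists of two nearly coincident lines, joined at a large distance $R$ by a thin fold. Along a shrinking curve the quantity $j=H\rho$ is constant. A fold at distance $R$ turns the normal through the angle $\pi+2\pi R^{-2}$, to leading order.

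The fold pulls the two lines together with a force of size $j$, and it adds about $jR^{-4}$ to $F$. This suggests that $\gamma\sim j$, $R^2\sim|\log\gamma|$ and $F-\Theta\sim\gamma/|\log\gamma|^2$. The angle between the lines then decays like $1/\log\tau$, in agreement with the cusp asymptotics of Angenent--Vel\'azquez \cite{AV}.

In general there may be many folds, and we must show that their forces do not cancel. The Gauss image of each fold is a great arc slightly longer than $\pi$. In $\mathbb{RP}^n$ this is a closed geodesic followed by a very short segment. Closed geodesics have zero first variation, whereas a bounded number of very short segments cannot be in equilibrium.

\subsection{Technical overview}

The method of \cite{CIM,CM15,Z} extends a graph over the model beyond the radius $R$ at which $e^{-R^2/4}=\gamma$. For a hyperplane this is impossible, because a fold may sit at exactly that radius. So we treat curved and flat sheets separately.

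For curved sheets we prove an extension step from convexity, using Theorem \ref{thm:sheet} and a version of the convexity estimate with a rate. We then apply Zhu's improvement step.

For flat sheets we use Huisken's equation for $A/H$, in the effective form introduced in \cite{CM15}, to identify the folds. The Gauss image argument above bounds $\int H^2\rho$ by $C\gamma$. A radial first variation then gains the factor $R^{-4}$.

\subsection{Outline of the paper}

Section \ref{sec:prelim} fixes notation and states the results we quote. Section \ref{sec:sheet} proves the sheeting theorem, and Section \ref{sec:scale} applies it to the rescaled flow. Curved sheets are studied in Section \ref{sec:curved} and flat sheets in Section \ref{sec:flat}. Theorem \ref{thm:loj} is proved in Section \ref{sec:loj} and Theorem \ref{thm:main} in Section \ref{sec:app}. The convexity rate is in Appendix \ref{sec:convex}.

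\section{Preliminaries}\label{sec:prelim}

All hypersurfaces are immersed. Thus $\Sigma\cap B$ means the preimage of $B$, and integrals count multiplicity. We set $A=\nabla\nu$, with eigenvalues $\lambda_1\le\dots\le\lambda_n$ and trace $H$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\cL=\Delta-\frac12\nabla_{x^\top}$. The norm $\|\cdot\|$ is that of $L^2(\rho)$; in integrals the weight is always displayed. Constants $c,C>0$ may change between lines.

Proper immersions $\Sigma_i$ converge locally smoothly to $\Sigma_\infty$ if, on each ball, $\Sigma_i$ is eventually a normal graph over $\Sigma_\infty$ of a function tending smoothly to zero. The graph over one component is a \emph{sheet}. Local bounds on area and on all $\nabla^lA$ give a convergent subsequence \cite{Bre}.

\subsection{Mean convex flows}

Fix a flow as in Theorem \ref{thm:main}. Huisken's formula \cite{Hu90} reads $\frac{d}{d\tau}F(\Sigma_\tau)=-\|\phi\|^2$. By monotonicity and the maximum principle, there is $\Lambda$ which bounds the entropy and all area ratios of $M_t$, and for which
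\begin{equation}\label{eq:pinch}
|A|\le\Lambda H.
\end{equation}
The convexity estimate \cite{HS} states that for each $\eta>0$ there is $C_\eta$ with
\begin{equation}\label{eq:HS}
\lambda_1\ge-\eta H-C_\eta\qquad\text{on every }M_t.
\end{equation}

\subsection{Identities}

Put $E=\nabla^2\phi+\phi A^2$. On any hypersurface, the Codazzi equation and Simons' identity give
\begin{gather}
\nabla H=\tfrac12Ax^\top-\nabla\phi,\qquad \div(\rho A)=-\rho\nabla\phi,\label{eq:divA}\\
\cL A+(|A|^2-\tfrac12)A=-E,\qquad \cL H+(|A|^2-\tfrac12)H=-\tr E.\label{eq:simons}
\end{gather}
Where $H>0$, set $S=A/H$, with eigenvalues $s_i=\lambda_i/H$. Then \eqref{eq:simons} gives
\begin{equation}\label{eq:S}
\div(H^2\rho\,\nabla S)=-\rho\,(HE-A\tr E).
\end{equation}
The Codazzi equation for $HS$, written in an eigenframe, gives
\begin{equation}\label{eq:codazzi}
|s_j|\,|\nabla_i\log H|\le2|\nabla S|\qquad(i\ne j).
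\end{equation}
Finally, for any compactly supported ambient vector field $X$,
\begin{equation}\label{eq:firstvar}
\int_\Sigma\big(\div_\Sigma X-\tfrac12\langle x,X\rangle\big)\rho=-\int_\Sigma\phi\,\langle X,\nu\rangle\rho.
\end{equation}

\subsection{Cylinders}

By a \emph{cylinder} we mean a noncompact shrinker $\Gamma=\mathring\Gamma^k\times\R^{n-k}$ of type (2) or (3) in Theorem \ref{thm:main}. We write $\Gamma_V$ for the normal graph of $V$, and $\phi_V$ for its shrinker quantity.

\begin{theorem}[{\cite[Theorem 7.2 and Proposition 5.5]{Z}}]\label{thm:zhu}
Let $\Gamma$ be a cylinder and let $\theta>0$. There is $\epsilon_2>0$ for which the following hold.
\begin{enumerate}
\item[(a)] Given $\epsilon_1>0$ and constants $C_l$, let $s$ be sufficiently large. Suppose that a hypersurface in $B_s$ is the graph of $U$ over a rotation of $\Gamma$, and that on $B_s$,
\[
\|U\|_{C^2}\le\epsilon_2,\quad\|U\|^2\le e^{-s^2/8},\quad\|\phi\|\le2e^{-s^2/4},\quad|\nabla^lA|\le C_l.
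\]
Put $s'=s/(1+\theta)$. Then in $B_{s'}$ it is the graph of $V$ over a rotation of $\Gamma$, with $\|V\|_{C^2}\le\epsilon_1$ and $\|V\|^2\le e^{-s'^2/4}$.
\item[(b)] If $V$ has compact support and $\|V\|_{C^2}\le\epsilon_2$, then
\[
|F(\Gamma_V)-F(\Gamma)|\le C\big(\|\phi_V\|\,\|V\|+\|V\|^3\big).
\]
\end{enumerate}
\end{theorem}

These results require $\mathring\Gamma$ to be simply non-integrable. With $L=\cL+|A|^2+\frac12$, this means three things: $\ker(\cL+\frac12)$ is spanned by the coordinates; all solutions of $Lu=\frac j2u$, $j=0,1,2,\dots$, come from rotations, translations and dilation; and a certain curvature integral $B_1$ is nonzero. This is verified for spheres and Abresch--Langer curves in \cite[Section 2]{Z}.

It also holds for finite covers of the curves. Eigenspaces on a closed curve have dimension at most two, $H$ is still the ground state of $L$, and $B_1$ is multiplied by the degree. So only $\ker L$ needs checking. On the $m$-fold circle, $L$ acts on the $j$th Fourier mode by $1-j^2/(2m^2)\ne0$. On an Abresch--Langer curve, $\ker L$ is one-dimensional. The monodromy of $Lu=0$ has determinant one, so it is a nontrivial unipotent matrix, and so are its powers. Hence the kernel does not grow on a cover.

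\section{The sheeting theorem}\label{sec:sheet}

We prove Theorem \ref{thm:sheet} by a De Giorgi iteration for the set on which the hypersurface is nearly vertical. As in Brakke's theory \cite{Br,KT}, the energy is controlled by comparing an area at an earlier and a later time. We use an area which is a null Lagrangian away from that set.

Suppose the theorem fails for flows $M^i_t$ with $\epsilon_i\to0$ and $|A|\to\infty$ over the origin at time $0$. The hypotheses give $|A|\le C(H+\epsilon_i)$, so $\iint|A|^2\to0$.

\subsection{The limit}

Let $f(x,\nu)$ be smooth with compact support. Using $\partial_t\nu=\nabla H$ and integrating by parts once, we get
\begin{equation}\label{eq:ddtf}
\Big|\frac d{dt}\int f\Big|\le C\|f\|_{C^2}\int_{\spt f}(|A|+|A|^2).
\end{equation}
Choose times at which $\int|A|^2\to0$. By Allard's compactness theorem \cite{All}, a subsequence of those slices converges to a stationary integral varifold $V$. By \eqref{eq:ddtf}, $M^i_t\to V$ uniformly in $t$.

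We claim that $V$ is a finite sum of hyperplanes in $B_{1/2}$ (compare \cite{Hut}). For any smooth function $f$ of the tangent plane, the first variation of $fM^i_t$ is at most $C\int|A|$. So $fV$ is stationary. Hence the part of $V$ whose tangent plane lies in a given Borel set is stationary and integral. If it meets $B_{1/2}$, its mass is at least a dimensional constant. Therefore only finitely many tangent planes occur in $B_{1/2}$. A stationary varifold with constant tangent plane is invariant under translation along that plane, and the claim follows.

By the clearing out lemma \cite{Br}, limits in $B_1$ of points of $M^i_t$, $|t|\le\frac12$, lie in $\spt V$. In particular $0\in\spt V$. Choose a unit vector $e$ and $\delta>0$ so that
\[
v:=\langle\nu,e\rangle
\]
satisfies $|v|>4\delta$ on all these hyperplanes. Let $y$ be the projection to $e^\perp$, and let $D_r\subset e^\perp$ be the disc of radius $r$.

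Choose a small cylinder $\overline D_{2r}\times[-h,h]e$ which meets only the hyperplanes through $0$, and whose top and bottom miss them. Let $Q$ be their total multiplicity. We restrict $M^i_t$ to this cylinder. Then $y$ is proper over $D_{2r}$ for large $i$ and $|t|\le\frac12$. Constants in this section may depend on these choices, but not on $i$.

\subsection{An energy inequality}

\begin{lemma}\label{lem:energy}
For $a\in[\delta,2\delta]$ there is a function $\Xi(v)$, bounded uniformly in $a$ and equal to $|v|$ for $|v|\ge a$, such that for large $i$ and all $\psi=\psi(y)\in C_c^\infty(D_{2r})$,
\[
\frac d{dt}\int\Xi\psi^2\le-c\int_{\{|v|<a\}}|A|^2\psi^2+C\int_{\{|v|\le a\}}(\psi^2+|D\psi|^2).
\]
\end{lemma}

\begin{proof}
Let $G$ be smooth and even, with $G=|v|$ for $|v|\ge\delta$ and $G''>0$ for $|v|<\delta$. Then $G-vG'$ is positive for $|v|<\delta$ and zero elsewhere. We have
\[
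\partial_tv=\langle\nabla H,e^\top\rangle,\quad\nabla v=Ae^\top,\quad\div e^\top=-Hv,\quad D_e\psi=0.
\]
An integration by parts therefore gives
\begin{equation}\label{eq:G}
\frac d{dt}\int G\psi^2=-\int G''HA(e^\top,e^\top)\psi^2-\int(G-vG')\big(H^2\psi^2+HD_\nu\psi^2\big).
\end{equation}
Both integrands vanish for $|v|\ge\delta$. By almost convexity, $-G''HA(e^\top,e^\top)\le C\epsilon_i(H^2+1)$. Also $G-vG'\ge c$ for $|v|\le\delta/2$.

Next, $(\partial_t-\Delta)v=|A|^2v$. So for a smooth function $\chi(v)$,
\begin{equation}\label{eq:chi}
\begin{split}
\frac d{dt}\int\chi\psi^2={}&\int\big(v\chi'|A|^2-\chi''|\nabla v|^2-\chi H^2\big)\psi^2\\
&-\int\big(\chi'\langle\nabla v,\nabla\psi^2\rangle+\chi HD_\nu\psi^2\big).
\end{split}
\end{equation}
We apply this to $\chi=(a-\frac12G(2v))_+$, by approximating the positive part with smooth convex functions. The corner contributes with the favourable sign. The remaining terms in the first bracket are at most $-\frac\delta2|A|^2$ for $\delta/2\le|v|<a$, and at most $C|A|^2$ for $|v|<\delta/2$.

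Set $\Xi=G+c_1\chi$. Since $|A|^2\le C(H^2+1)$, the positive term on $\{|v|<\delta/2\}$ is absorbed by \eqref{eq:G} when $c_1$ is small. The term containing $\epsilon_i$ is then absorbed for large $i$. The terms containing $D\psi$ are at most $C|A||\psi||D\psi|$ and are supported in $\{|v|\le a\}$. Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{The iteration}

Put $b_j=1+2^{-j}$ and $I_j=\{|t|\le b_j/4\}$. Let $W_j(t)=\{|v|<b_j\delta,\ |y|<b_jr\}\subset M^i_t$, and set
\[
m_j(t)=|W_j(t)|,\qquad e_j(t)=\int_{W_j(t)}(1+|A|^2),\qquad U_j=\int_{I_j}e_j\,dt.
\]
By the choice of $\delta$, we have $U_0\to0$ as $i\to\infty$. Let $\beta=\frac n{n-1}\in(1,2]$. In this subsection $C_j$ denotes a constant of the form $C^{j+1}$.

Take a cutoff $\zeta(y,v)$ equal to $1$ on $W_{j+1}$ and supported in $W_j$. Applying \eqref{eq:ddtf} and the Michael--Simon inequality \cite{MS} to $\zeta$ gives, respectively,
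\begin{equation}\label{eq:mj}
\sup_{I_j}m_{j+1}\le C_jU_j,\qquad m_{j+1}\le C_j(m_je_j)^{\beta/2}\le C_je_j^\beta.
\end{equation}
Since $\beta/2\le1$, H\"older's inequality yields $\int_{I_j}m_{j+2}\,dt\le C_jU_j^\beta$.

Choose times $t_-<0<t_+$ in $I_j\setminus I_{j+1}$ with $e_j(t_\pm)\le C_jU_j$. Apply Lemma \ref{lem:energy} with $a=b_{j+3}\delta$, and with $\psi$ equal to $1$ on $D_{b_{j+3}r}$ and supported in $D_{b_{j+2}r}$. This gives
\begin{equation}\label{eq:Uj}
U_{j+3}\le C_jU_j^\beta+C\Big|\int_{M^i_{t_-}}\Xi\psi^2-\int_{M^i_{t_+}}\Xi\psi^2\Big|.
\end{equation}

To estimate the last term, fix $t=t_\pm$. Let $\omega(v)$ be a cutoff equal to $1$ for $|v|\ge\delta$ and to $0$ for $|v|\le\delta/2$. Let $N(y)$ be the sum of $\omega(v)$ over the fibre above $y$. This function is smooth, and it is an integer outside the projection of $\{|v|<\delta\}$. With $D=D_{b_{j+2}r}$, the area formula gives
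\begin{gather*}
\Big|\int\Xi\psi^2-\int_DN\psi^2dy\Big|+\int_D\dist(N,\mathbb Z)\,dy\le Cm_{j+2},\\
\int_D|\nabla N|\,dy\le Ce_j.
\end{gather*}

Varifold convergence shows that $N\to Q$ as distributions, uniformly in $t$. Suppose that $C_jU_j\le1$, for a large enough $C_j$. Then $e_j(t)$ is small, and by the Poincar\'e inequality $w=(|N-Q|-\frac14)_+$ vanishes on half of $D$. The Sobolev inequality gives $\int_Dw^\beta\le Ce_j^\beta$. Since $|N-Q|\le\dist(N,\mathbb Z)+Cw^\beta$, we deduce from \eqref{eq:mj} that
\[
\Big|\int_{M^i_{t_\pm}}\Xi\psi^2-Q\int_D\psi^2dy\Big|\le C_jU_j^\beta.
\]

Thus $U_{j+3}\le C^{j+1}U_j^\beta$ whenever $C^{j+1}U_j\le1$. For large $i$ the number $U_0$ is small, and induction gives $U_j\to0$. Hence $|v|\ge\delta$ over $D_r$ for $|t|\le\frac14$.

The projection is now a proper local diffeomorphism. So this part of the flow is a finite union of graphical flows, with gradient at most $1/\delta$. The interior estimates of \cite{EH} bound their curvature over the origin at time $0$, independently of $i$. This contradiction proves Theorem \ref{thm:sheet}.\qed

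\section{Estimates at the shrinker scale}\label{sec:scale}

Return to the rescaled flow \eqref{eq:rescaled}. Following \cite{CM15}, define the shrinker scale $R=R(\tau)$ by
\[
e^{-R^2/4}=\gamma.
\]
Then $R\to\infty$ as $\tau\to\infty$, and $R^2\le8\log\tau$.

\begin{proposition}\label{prop:scale}
Fix $l\ge0$. For large $\tau$ and $|\sigma-\tau|\le\frac14$, on $\Sigma_\sigma\cap B_{1.1R}$ we have
\begin{equation}\label{eq:scale}
|\nabla^lA|\le C_l\langle x\rangle^{l+1},\quad|\nabla^l\phi|\le\gamma^{1/3},\quad\|E\|\le\gamma^{4/5},\quad A\ge-\gamma^{1/24}.
\end{equation}
\end{proposition}

\begin{proof}
On $B_{1.4R}$ we have $\rho\ge c\gamma^{1.96}$. So the unweighted integral of $\phi^2$ over this ball, for times in $[\tau-1,\tau+1]$, is at most $C\gamma^{0.04}$.

Let $|\sigma-\tau|\le\frac12$ and $x\in\Sigma_\sigma\cap B_{1.3R}$. Consider the MCF $\sqrt{-t}\,\Sigma_{\sigma-\log(-t)}$ in the two-sided parabolic ball about $(x,-1)$ of radius $\ell=c/\langle x\rangle$. Since $H\le|x|/2+|\phi|$ on the rescaled flow,
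\[
\ell^{-n}\iint H^2\le Cc^2+C\ell^{-n}\gamma^{0.04}.
\]
For small $c$ and large $\tau$, this and \eqref{eq:HS} allow us to apply Theorem \ref{thm:sheet}. We get $|A|\le C\langle x\rangle$, and interior estimates \cite{EH} bound the derivatives on $B_{1.2R}$.

On a parabolic ball of radius $c/R$ in the flow, each spacetime derivative of $\phi$ is now bounded by a power of $R$. Its unweighted $L^2$ norm there is at most $C\gamma e^{|x|^2/8}$. Interpolating with a high derivative gives
\[
|\nabla^l\phi|\le R^{C_l}\big(\gamma e^{|x|^2/8}\big)^{9/10}.
\]
This implies the second and third estimates.

For the last, suppose $\lambda_1<-\gamma^{1/24}\le-\tau^{-1/12}$ at some point. On the intrinsic ball of radius $\tau^{-1/10}$ about it we then have $\lambda_1\le-\tau^{-1/11}H$, and also $H\ge c\tau^{-1/12}$ by \eqref{eq:pinch}. So the integral of $H^{n+2}$ over this ball is at least a fixed power of $\tau^{-1}$. But Lemma \ref{lem:rate}, rescaled, bounds it by $e^{-\sigma}\exp(\tau^{10/11})$. This is impossible for large $\tau$.
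\end{proof}

\begin{corollary}\label{cor:limits}
For any $\sigma_i\to\infty$, a subsequence of $\Sigma_{\sigma_i}$ converges locally smoothly to a shrinker $\Sigma_\infty$ of the form stated in Theorem \ref{thm:main}, with $F(\Sigma_\infty)=\Theta$.
\end{corollary}

\begin{proof}
By \eqref{eq:scale} there is a smooth proper limit with $\phi=0$, $|A|\le\Lambda H$ and $|\nabla^lA|\le C_l\langle x\rangle^{l+1}$. The area ratio bound gives $F(\Sigma_\infty)=\Theta$. Each component has $F\ge1$, so there are finitely many.

On a component, either $H\equiv0$ or $H>0$, by \eqref{eq:simons}. In the first case it is a hyperplane through the origin. In the second, pair \eqref{eq:S} with $S$ and integrate by parts, which the polynomial bounds permit. This gives $\nabla S=0$. By Huisken's argument \cite[Theorem 5.1]{Hu93}, a complete shrinker with $H>0$ and $\nabla S=0$ is a round sphere or cylinder, or the product of $\R^{n-1}$ with a convex shrinking curve. Such a curve is bounded, hence closed by properness, and closed shrinking curves are classified in \cite{AL}.
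\end{proof}

\subsection{Standing assumptions}\label{sec:standing}

In Sections \ref{sec:curved} and \ref{sec:flat} we fix a sequence $\tau_i\to\infty$. Choose $\sigma_i$ within $\frac18$ of $\tau_i$ such that
\begin{equation}\label{eq:phiL2}
\|\phi\|\le2\gamma(\tau_i)\qquad\text{on }\Sigma_{\sigma_i}.
\end{equation}
Pass to a subsequence with $\Sigma_{\sigma_i}\to\Sigma_\infty$, drop the index, and write $\Sigma=\Sigma_\sigma$. All statements are for large $i$. Constants may depend on $\Sigma_\infty$, but not on $i$.

Set $\mu=1/(100n)$, $\kappa=\mu/2$ and $R'=(1+\kappa)R$. By the area ratio bound, for each fixed $m$,
\begin{equation}\label{eq:tail}
\int_{\Sigma\setminus B_{R'-2}}\langle x\rangle^m\rho\le\gamma^{1+\kappa}.
\end{equation}

\section{Curved sheets}\label{sec:curved}

\subsection{Extension step}

The next lemma replaces \cite[Proposition 8.1]{Z}, which needs an embedded limit of multiplicity one or a global curvature bound. The issue is that a sheet might fold over and join another sheet. We exclude this by following convex cross-sections, in the spirit of van Heijenoort \cite{vH}.

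\begin{lemma}\label{lem:extend}
Let $\Gamma$ be a cylinder and $\epsilon_2>0$. There are $\epsilon_1,s_0,C_l$ such that the following holds for $s_0\le s\le R$. If a component of $\Sigma\cap B_s$ is a graph over a rotation of $\Gamma$ with $C^2$ norm at most $\epsilon_1$, then this graph extends to a component of $\Sigma\cap B_{(1+\mu)s}$, with $C^2$ norm at most $\epsilon_2$ and with $|\nabla^lA|\le C_l$.
\end{lemma}

\begin{proof}
Use coordinates $x=(z,y)\in\R^{k+1}\times\R^{n-k}$ adapted to the cylinder, and let $D_a=\{|y|<a\}\subset\R^{n-k}$. In Steps 1--3 the constants are independent of $s$ and of small $\epsilon_1$.

\emph{Step 1: a strictly convex perturbation.} Put $\varepsilon=4\gamma^{1/24}$, and let $\widetilde\Sigma$ be the normal graph of $-\varepsilon|x|^2/2$ over $\Sigma\cap B_{1.1R}$. Its Weingarten map is
\[
A+\varepsilon\big(I-\langle x,\nu\rangle A+\tfrac12|x|^2A^2\big)+O(\varepsilon^2R^C).
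\]
By \eqref{eq:scale}, all its principal curvatures are positive. It is $\varepsilon R^C$-close to $\Sigma$ in $C^2$, so its shrinker quantity is uniformly $o(1)$. In Steps 2 and 3 all quantities refer to $\widetilde\Sigma$.

\emph{Step 2: the support function.} Write $\nu=(\nu^z,\nu^y)$. By strict convexity,
\[
\mathcal G=(\nu^z/|\nu^z|,\,y)
\]
is a local diffeomorphism from $\{\nu^z\ne0\}$ to $\Sph^k\times\R^{n-k}$. Let $\vartheta:\mathring\Gamma\to\Sph^k$ be the Gauss map, which is a covering. The given graph provides an injective map $P:\mathring\Gamma\times D_{s-2}\to\widetilde\Sigma$ with $\mathcal G(P(p,y))=(\vartheta(p),y)$.

Let $s_1\le(1+4\mu)s$ be maximal such that $P$ extends with this property over $D_{s_1}$. The extension is injective, by uniqueness of lifts of rays in $D_{s_1}$. Set $h(p,y)=\langle z(P(p,y)),\vartheta(p)\rangle$. Then $\nu$ is a positive multiple of $(\vartheta,-D_yh)$, and
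\[
D_y^2h=-|\nu^z|^{-1}A(D_yP,D_yP)<0.
\]
Thus $h(p,y)\le2h(p,y/2)-h(p,0)\le C$. On each cross-section, $|z|=h$ at the maximum of $|z|$. Hence $|h|\le|z|\le C$, and the image of $P$ lies in $B_{1.05R}$. Concavity now gives
\begin{equation}\label{eq:concave}
\langle D_yh(p,y),y'-y\rangle\ge-C\qquad\text{for all }y,y'\in D_{s_1}.
\end{equation}

\emph{Step 3: $s_1=(1+4\mu)s$.} Suppose not. If $D_yh$ were bounded, the image of $P$ would lie in a compact subset of $\{\nu^z\ne0\}$, and $P$ would extend further. So $|D_yh|\to\infty$ along a sequence whose images converge to a point $q\in\widetilde\Sigma$. By \eqref{eq:concave}, $|y(q)|=s_1$ and $\nu(q)=(0,y(q)/s_1)$.

Near $q$, the hypersurface is a strictly convex cap over a hyperplane containing the $z$-directions. So the cross-sections that pass close to $q$ are small embedded spheres. By continuity, these are the cross-sections $P(\mathring\Gamma\times\{y\})$ for all $y\in D_{s_1}$ near $y(q)$. Since $P$ is injective, $\vartheta$ has degree one, and so $\mathring\Gamma=\Sph^k_{\sqrt{2k}}$.

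In this remaining case, the cross-sections bound convex bodies whose union is a convex region $K$ over $D_{s_1}$. Consider the barriers
\[
Z_a=\{|z|\le1,\ \Phi\le a\},\qquad\Phi=|y|+5\mu s|z|^2.
\]
Points with $|z|\le1$ and $|y|\le s-2$ are interior to $K$. This covers all of $Z_{s-2}$, and also $Z_a\cap\{|z|=1\}$ for $a\le s_1$.

Increase $a$ from $s-2$. Either $Z_a$ touches $\widetilde\Sigma$ from inside $K$ for some $a<s_1$, or $Z_{s_1}$ does so at $q$. At the point of contact, $|y|\ge s-2$, $|z|<1$ and $\nu=D\Phi/|D\Phi|$. As $\Phi$ is convex, $H\le\Delta\Phi/|D\Phi|$ there. Since $|D\Phi|\le s$, we obtain
\[
\tfrac12\langle x,\nu\rangle-H\ge\frac{\frac12(s-2)-10\mu ns-1}{|D\Phi|}\ge\frac14.
\]
This contradicts Step 1.

\emph{Step 4: closeness to the cylinder.} By \eqref{eq:concave} and Step 3, $|D_yh|\le C/s$ for $|y|\le(1+3\mu)s+1$. Thus $|\langle x,\nu\rangle|\le C$ there. Let $N$ be the corresponding part of $\Sigma$ over $D_{(1+3\mu)s}$. It is proper over this disc, and on it $|A|\le\Lambda H\le C$.

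By \eqref{eq:scale}, the rescaled flow moves by at most $\gamma^{1/4}$ in $C^2$ during $[\sigma-\frac18,\sigma]$. Following $N$ backwards and undoing the rescaling, we obtain a MCF $N_t$, $-e^{1/8}\le t\le-1$, with $N_{-1}=N$. It has bounded curvature, and $N_t$ is $o(1)$-close in $C^2$ to $\sqrt{-t}\,N$. Interior estimates give the bounds on $\nabla^lA$.

At time $t=-(1+3\mu)^2$, the part of $N_t$ over $D_{(1+2\mu)s}$ is $2\epsilon_1$-close to $\sqrt{-t}\,\Gamma$. We claim that it is $\epsilon_2$-close to $\Gamma$ over $D_{(1+\mu)s}$ at time $-1$, if $\epsilon_1$ and $1/s_0$ are small. Otherwise, translate in $y$ and take a limit as $\epsilon_1\to0$ and $s\to\infty$. This produces a complete flow of bounded curvature which starts at the cylinder but is not the shrinking cylinder, contrary to \cite{CY}.
\end{proof}

\subsection{Gaussian area}

We now run the extension--improvement iteration of \cite{CIM,CM15,Z} on a single sheet.

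\begin{proposition}\label{prop:curved}
Let $\Gamma$ be a component of $\Sigma_\infty$ other than a hyperplane. The sheet over $\Gamma$ extends to a component $\Sigma^\Gamma$ of $\Sigma\cap B_{R'}$ which contains no other sheet, and
\[
F(\Sigma^\Gamma)\le F(\Gamma)+\gamma^{1+\kappa}.
\]
\end{proposition}

\begin{proof}
If $\Gamma=\Sph^n_{\sqrt{2n}}$, the sheet is closed. The operator $L=\Delta+1$ is invertible, so $|F(\Sigma^\Gamma)-F(\Gamma)|\le C\|\phi\|^2\le C\gamma^2$.

Now let $\Gamma$ be a cylinder. Take $\theta=\mu/10$, then $\epsilon_2$ from Theorem \ref{thm:zhu}, and then $\epsilon_1$ from Lemma \ref{lem:extend}. Consider the statement:
\begin{itemize}
\item[$(\star_s)$] The sheet extends to a component of $\Sigma\cap B_s$ which is the graph of $U$ over a rotation of $\Gamma$, with $\|U\|_{C^2}\le\epsilon_1$ and $\|U\|^2\le e^{-s^2/4}$.
\end{itemize}
It holds at a fixed large $s$, by smooth convergence. If it holds at some $s\le R$, Lemma \ref{lem:extend} extends $U$ to $B_{(1+\mu)s}$, with
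\begin{equation}\label{eq:Uext}
\|U\|^2\le e^{Cs}e^{-s^2/4}\le e^{-(1+\mu)^2s^2/8}.
\end{equation}
By \eqref{eq:phiL2} and Theorem \ref{thm:zhu}(a), $(\star)$ then holds at $\min\{(1+\mu)s,R\}/(1+\theta)$. After finitely many steps we reach $s=R/(1+\theta)$.

Extend once more, to radius $R_1=\frac{1+\mu}{1+\theta}R>R'+3$, and cut off $U$ between radii $R_1-2$ and $R_1-1$. The resulting function $V$ satisfies
\[
\|V\|^2\le e^{CR}\gamma^{1/(1+\theta)^2},\qquad\|\phi_V\|^2\le C\gamma^2+e^{CR}\gamma^{(1+\mu)^2/(1+\theta)^2}.
\]
Since $\frac{1+(1+\mu)^2}{2(1+\theta)^2}\ge1+0.7\mu$, Theorem \ref{thm:zhu}(b) gives $F(\Sigma^\Gamma)\le F(\Gamma_V)\le F(\Gamma)+\gamma^{1+\kappa}$.
\end{proof}

\section{Flat sheets}\label{sec:flat}

Let $\Sigma'$ be what remains of $\Sigma\cap B_{R'}$ after removing the components $\Sigma^\Gamma$. It is properly immersed in $B_{R'}$. In any fixed ball it consists of the sheets over the $Q\ge0$ hyperplanes of $\Sigma_\infty$.

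Let $\psi$ be a radial cutoff with bounded derivatives, equal to $1$ on $B_{R'-2}$ and supported in $B_{R'-1}$. Unless indicated otherwise, integrals in this section are over $\Sigma'$. Define
\[
I=\int H^2\psi^2\rho.
\]
Then $I\to0$, because $H\to0$ locally and $H\le C\langle x\rangle$. Integrating the equation for $H$ in \eqref{eq:simons} against $\psi^2\rho$, and using \eqref{eq:phiL2} and \eqref{eq:tail}, gives
\begin{equation}\label{eq:L1}
\int H\psi^2\rho\le C\int H^3\psi^2\rho+C\gamma.
\end{equation}

The main estimate of this section is the following.

\begin{proposition}\label{prop:force}
$I\le C\gamma$.
\end{proposition}

In proving it we may assume $I\ge\gamma$. Define $r$ by $I=e^{-r^2}$, so that $r\to\infty$ and $2r\le R$. We write $a\approx b$ if $|a-b|\le\gamma^c$ for some $c>0$. Such errors absorb every power of $R$ and of $r$.

The unweighted integral of $H^2$ over $B_{r+1}$ is at most $e^{-r^2/2}$. With the gradient bound in \eqref{eq:scale}, this gives
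\begin{equation}\label{eq:core}
H\le e^{-cr^2}\qquad\text{on }\Sigma'\cap B_r.
\end{equation}
In particular, there are unit vectors $\nu_1,\dots,\nu_Q$ such that every normal of $\Sigma'\cap B_2$ is within $Ce^{-cr^2}$ of one of them.

\subsection{Structure of the folds}

\begin{lemma}\label{lem:rank}
On the part of $\Sigma'$ where $|x|\le2r+1$ and $H\ge r^{-9}$, the eigenvalue $\lambda_n$ is simple. Let $e$ be a local unit eigenvector field for it, and put $q=\langle x,e\rangle$. Then
\begin{gather}
A\approx He\otimes e,\qquad\nabla e\approx0,\label{eq:rank}\\
\nabla\log H\approx\tfrac12qe,\qquad\nabla q\approx(1-2H^2)e,\label{eq:ode}\\
r^2/2\le4H^2+q^2\le5r^2.\label{eq:size}
\end{gather}
\end{lemma}

\begin{proof}
Pair \eqref{eq:S} with $\psi^2S$. Using $|S|\le\Lambda$, \eqref{eq:scale}, \eqref{eq:tail} and $I\ge\gamma$, we get
\[
\int H^2|\nabla S|^2\psi^2\rho\le C\gamma^{1+\kappa}+C\gamma^{4/5}I^{1/2}\le C\gamma^\kappa I.
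\]
On $B_{2r+3}$ we have $\rho\ge ce^{-3r}I$. Each derivative of the tensor $H^2\nabla S=H\nabla A-\nabla H\otimes A$ is bounded by a power of $R$. By interpolation, this tensor and its derivative are $\approx0$ on $B_{2r+2}$. So $\nabla S\approx0$ and $\nabla^2S\approx0$ wherever $|x|\le2r+2$ and $H\ge r^{-11}$.

Commuting the two derivatives and using the Gauss equation gives $\lambda_i\lambda_n(\lambda_i-\lambda_n)\approx0$. Hence $S\approx\Pi/k$, where $\Pi$ is an orthogonal projection of locally constant rank $k$.

Suppose $k\ge2$ at a point with $|x|\le2r+1$ and $H\ge r^{-10}$. By \eqref{eq:codazzi}, $\nabla H\approx0$ wherever $k\ge2$. Interpolation on a ball of radius $r^{-13}$ gives $\nabla^2H\approx0$ at the point. Then \eqref{eq:simons} gives $|A|^2\approx\frac12$, that is, $H^2\approx k/2$. Follow $-x^\top$ at unit speed. Along this path $H$ stays nearly constant, so $|x^\top|^2\approx|x|^2-2k$. The path therefore reaches $B_r$ within length $Cr$, contradicting \eqref{eq:core}.

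So $k=1$ at these points, which gives \eqref{eq:rank}. Equation \eqref{eq:ode} follows from \eqref{eq:divA} and $\nabla x^\top=g-\langle x,\nu\rangle A$, where $g$ is the metric.

Finally, put $w=x^\top-qe$, so that $|x|^2\approx4H^2+q^2+|w|^2$. This gives the upper bound in \eqref{eq:size}. If the lower bound fails, follow $-w$ at unit speed. By \eqref{eq:ode}, $H$ and $q$ stay nearly constant. So $|x|$ decreases at rate $|w|/|x|\ge\frac12$ until the path reaches $B_r$. This again contradicts \eqref{eq:core}.
\end{proof}

Put $\delta=r^{-8}$, and define the ridge
\[
N=\{q=0,\ H>1,\ |x|<2r+\tfrac34\}.
\]
By \eqref{eq:ode} it is a hypersurface of $\Sigma'$ with normal $\approx\pm e$. From each point of $N$, follow the integral curve of $e$ in both directions until $H=\delta$. We call the resulting curve an \emph{arc}, and let $\Omega$ be the union of the arcs.

\begin{lemma}\label{lem:arcs}
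The arcs are well defined and disjoint, and have the following properties.
\begin{enumerate}
\item[(a)] $\int_{\Sigma'\setminus\Omega}H^2\psi^2\rho\le r^{-6}I$.
\item[(b)] In the parametrization of $\Omega$ by $N$ and arclength $s$, the measure $H\rho\,d\mu$ equals $j\,d\mu_N\,ds$ up to a factor $\approx1$, where $j=H\rho|_N$.
\item[(c)] Parametrize an arc by $\vartheta=\int H\,ds$. Then $\vartheta$ ranges over $[0,\pi+\alpha]$, where $\frac13r^{-2}\le\alpha\le15r^{-2}$. Moreover $(\nu,e)\approx(\omega,\omega')$ for a unit speed geodesic $\omega(\vartheta)$ of the unit sphere.
\item[(d)] At an endpoint of an arc, $\nu$ is within $r^{-6}$ of one of $\nu_1,\dots,\nu_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along an integral curve of $e$, the pair $(\log H,q)$ solves
\begin{equation}\label{eq:system}
(\log H)'=q/2,\qquad q'=1-2H^2,
\end{equation}
with errors $\approx0$. For exact solutions $H^2+q^2/4-\log H$ is constant. Consider an exact solution whose data satisfy \eqref{eq:size} and $H\ge\delta$. Its maximum $H_0$ lies in $[r/3,2r]$. We have $q'\le-cr^2$ when $H\ge H_0/2$, and $|q|\ge cr$ when $r^{-9}\le H\le H_0/2$. So the interval on which $H\ge r^{-9}$ has length at most $Cr^{-1}\log r$, and contains exactly one zero of $q$.

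In the norm $r|\log H|+|q|$, the system has Lipschitz constant $Cr$ in this range. Gronwall's inequality therefore amplifies errors by only a power of $r$. So the actual solution is $\approx$ the exact one, and it remains in the region of Lemma \ref{lem:rank}. It follows that each arc exists and meets $N$ once. It also follows that $\Omega$ contains every point with $H>\delta$ and $|x|<2r+\frac12$.

For (a), the region $|x|\ge2r+\frac12$ contributes at most $r^Ce^{-r/2}I$. Splitting at radius $3r$ shows that $\int H^3\psi^2\rho\le CrI$. So by \eqref{eq:L1}, the region $H\le\delta$ contributes at most $C\delta rI$.

For (b), the parametrization has Jacobian $\approx1$, because $\div e\approx0$ and $e$ is almost normal to $N$. Also $(\log\rho)'=-q/2$, so $(\log(H\rho))'\approx0$.

For (c), \eqref{eq:rank} gives $d\nu/d\vartheta\approx e$ and $de/d\vartheta\approx-\nu$. On the exact solution, the substitution $u=H/H_0$ gives
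\[
\int H\,ds=2\int_{\delta/H_0}^1\frac{du}{\sqrt{1-u^2-H_0^{-2}\log(1/u)}}.
\]
The ratio $H_0^{-2}\log(1/u)/(1-u^2)$ is uniformly $O(r^{-2}\log r)$. Expanding in this ratio, and using $\int_0^1(1-u^2)^{-3/2}\log(1/u)\,du=\pi/2$, we find
\[
\int H\,ds=\pi+(1+o(1))\frac{\pi}{2H_0^2}.
\]

For (d), follow $-x^\top$ at unit speed from the endpoint. By \eqref{eq:divA} and the last estimate in \eqref{eq:scale}, the derivative of $H$ along this path is at most $\gamma^c$. So $H\le2\delta$, and $|x^\top|\ge|x|/2$, until the path reaches $B_1$. This takes length at most $Cr$, during which $\nu$ changes by at most $Cr\delta$.
\end{proof}

\subsection{The forces do not cancel}

\begin{proof}[Proof of Proposition \ref{prop:force}]
Let $J=\int_Nj\,d\mu_N$. Lemma \ref{lem:arcs}(a)--(c) gives $I\le5J$.

We first construct a test function on $\mathbb{RP}^n$. Start with $\ell=100r^{-2}$, and with the points $[\nu_i]$ as centres. Whenever two centres are within $8\ell$, discard one and replace $\ell$ by $9\ell$. After at most $Q$ steps, the centres are $8\ell$-separated and each $[\nu_i]$ is within $\ell$ of a centre. Also $\ell\le Cr^{-2}$.

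Let $u$ equal $\dist(\cdot,p)^2/(2\ell)$ on the ball of radius $2\ell$ about each centre $p$, cut off within radius $3\ell$. Regard $u$ as an even function on the unit sphere, with covariant derivative $D$. Then
\[
|Du|\le C,\qquad|D^2u|\le Cr^2,\qquad|D^3u|\le Cr^4.
\]

The vector $Y=Du(\nu)$ is tangent to $\Sigma'$, and $\nabla Y=D^2u\circ A$. Pair $\div(\rho A)=-\rho\nabla\phi$ with $\psi^2Y$ and integrate by parts:
\[
\int\langle A^2,D^2u\rangle\psi^2\rho=-\int\phi\,\div(\psi^2\rho Y)-\int A(Y,\nabla\psi^2)\rho.
\]
Since $|Y|\le C$ and $|\div Y|\le Cr^2H$, it follows that
\begin{equation}\label{eq:upper}
\int\langle A^2,D^2u\rangle\psi^2\rho\le C\gamma\,(1+r^2I^{1/2})\le C\gamma.
\end{equation}

On an arc, let $\omega$ be the geodesic from Lemma \ref{lem:arcs}(c). The function $u\circ\omega$ has period $\pi$, so
\[
\int D^2u(e,e)H\,ds\approx\int_0^{\pi+\alpha}(u\circ\omega)''d\vartheta=\int_0^\alpha(u\circ\omega)''d\vartheta.
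\]
By Lemma \ref{lem:arcs}(d), $\omega([0,\alpha])$ projects into the ball of radius $2\ell$ about a centre. So the last integral is at least $\alpha/(2\ell)\ge c$. Integrating over $N$, and using \eqref{eq:rank} and Lemma \ref{lem:arcs}(a),(b), we conclude that
\[
\int\langle A^2,D^2u\rangle\psi^2\rho\ge cJ-Cr^{-4}I\ge cI.
\]
Together with \eqref{eq:upper}, this proves the proposition.
\end{proof}

\subsection{Gaussian area}

We no longer assume $I\ge\gamma$.

\begin{proposition}\label{prop:flat}
$\int\psi^2\rho\le Q+C\gamma R^{-4}$.
\end{proposition}

\begin{proof}
Proposition \ref{prop:force} and \eqref{eq:L1} give $\int H\psi^2\rho\le CR\gamma$. As in \eqref{eq:core}, Proposition \ref{prop:force} also gives $H\le\gamma^c$ on $B_{R/2}$. Since $\langle x,\nu\rangle=2(H+\phi)$, we obtain
\begin{equation}\label{eq:split}
\int_{B_{R/2}}\big(|A|^2+\langle x,\nu\rangle^2\big)\rho\le\gamma^{1+c},\qquad\int\frac{\langle x,\nu\rangle^2}{\langle x\rangle^4}\psi^2\rho\le\frac{C\gamma}{R^4}.
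\end{equation}

Fix a smooth radial function $b$, supported in $B_2$ and equal to $1$ near the origin, with $\int_{\R^n}b\rho=1$. Define
\[
\xi(s)=-s^{-n}e^{s^2/4}\int_s^\infty(1-b(t))\,t^{n-1}e^{-t^2/4}\,dt.
\]
Then $\xi$ vanishes near $0$, and $s\xi'+(n-s^2/2)\xi=1-b$. For $s\ge2$ it equals $-\int_1^\infty t^{n-1}e^{-s^2(t^2-1)/4}dt$, so $|\xi|\le Cs^{-2}$ and $|\xi'|\le Cs^{-3}$.

Apply \eqref{eq:firstvar} on $\Sigma'$ with $X=\psi^2\xi(|x|)x$. By \eqref{eq:tail},
\[
\int(1-b)\psi^2\rho=\int\Big(\frac{\xi'}{|x|}\langle x,\nu\rangle^2-\phi\,\xi\,\langle x,\nu\rangle\Big)\psi^2\rho+O(\gamma^{1+\kappa}).
\]
By \eqref{eq:split} and \eqref{eq:phiL2}, the right side is at most $C\gamma R^{-4}$.

It remains to estimate $\int b\rho$. On each of the $Q$ sheets in $B_3$, the Poincar\'e inequality and \eqref{eq:split} give a unit vector $\bar\nu$ with $\int|\nu-\bar\nu|^2\le C\gamma^{1+c}$. The sheet is the graph over $\bar\nu^\perp$ of $f=\langle x,\bar\nu\rangle$, and
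\[
|f|+|Df|\le|\langle x,\nu\rangle|+C|\nu-\bar\nu|.
\]
Because $b\rho$ is radial, its integral over the sheet is $1+O(\int(f^2+|Df|^2))=1+O(\gamma^{1+c})$. Summing over the sheets completes the proof.
\end{proof}

\section{The {\L}ojasiewicz inequality}\label{sec:loj}

\begin{proof}[Proof of Theorem \ref{thm:loj}]
Recall that $R^2=4|\log\gamma|$. If the theorem fails, there is a sequence $\tau_i\to\infty$ along which $(F(\Sigma_{\tau+1})-\Theta)R^4/\gamma\to\infty$. Use this sequence in Section \ref{sec:standing}. By monotonicity, \eqref{eq:tail}, and Propositions \ref{prop:curved} and \ref{prop:flat},
\[
F(\Sigma_{\tau+1})\le F(\Sigma)\le\sum_\Gamma F(\Gamma)+Q+C\gamma R^{-4},
\]
where the sum is over the curved components of $\Sigma_\infty$. The first two terms on the right add up to $F(\Sigma_\infty)=\Theta$. This is a contradiction.
\end{proof}

\section{Application to uniqueness}\label{sec:app}

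\subsection{Finite length}

\begin{lemma}\label{lem:length}
For large $\tau$, we have $\int_\tau^\infty\gamma(\sigma)\,d\sigma\le C/\log\tau$.
\end{lemma}

\begin{proof}
Set $f_j=F(\Sigma_{2j})-\Theta+j^{-3}$ and $g_j=(f_j-f_{j+1})^{1/2}$. Then $g_j\ge\gamma(2j+1)$ and $(j+1)^{-3}\le g_j^{3/2}$. So Theorem \ref{thm:loj} gives $f_{j+1}\le Cg_j/|\log g_j|^2$ for large $j$. Considering separately the cases $g_j\ge f_{j+1}^{1/2}$ and $g_j<f_{j+1}^{1/2}$, we deduce
\begin{equation}\label{eq:discrete}
g_j\ge cf_{j+1}|\log f_{j+1}|^2.
\end{equation}
We claim that
\[
g_j\le C\int_{f_{j+1}}^{f_j}\frac{ds}{s|\log s|^2}.
\]
If $f_{j+1}\ge f_j/2$, this follows from $g_j=(f_j-f_{j+1})/g_j$ and \eqref{eq:discrete}. Otherwise the integral is at least $c|\log f_j|^{-2}$, while $g_j\le f_j^{1/2}$. Summing gives $\sum_{i\ge j}g_i\le C/|\log f_j|$.

Finally, \eqref{eq:discrete} implies $f_j-f_{j+1}\ge cf_{j+1}^2$, so $f_j\le C/j$. The lemma follows, because $\gamma\le g_{j-1}+g_j+g_{j+1}$ on $[2j,2j+2]$.
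\end{proof}

\subsection{Uniqueness of blowups}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Parametrize the rescaled flow so that $\partial_\tau x=\phi\nu$. Then
\[
\partial_\tau\phi=\cL\phi+(|A|^2+\tfrac12)\phi.
\]
Fix $L>0$. By Proposition \ref{prop:scale}, the geometry in $B_{L+3}$ is uniformly bounded for large $\tau$. Local parabolic estimates give
\[
\|\phi\|_{C^l(\Sigma_\tau\cap B_{L+2})}\le C(L,l)\,\gamma(\tau).
\]
By Lemma \ref{lem:length}, the integral of the right side over $[\tau,\infty)$ is $O(1/\log\tau)$.

Take $\tau_L$ large, and consider the points which lie in $B_{L+1}$ at time $\tau_L$. They remain in $B_{L+2}$ forever, and they include every point which lies in $B_L$ at a later time. On this set the velocity is integrable in every $C^l$ norm. So the induced metrics stay uniformly equivalent, and the immersions converge in $C^l$ at the rate $O(1/\log\tau)$.

Since $L$ was arbitrary, $\Sigma_\tau$ converges locally smoothly. Corollary \ref{cor:limits} identifies the limit.
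\end{proof}

\appendix

\section{A convexity estimate with a rate}\label{sec:convex}

We need to know how the constants in the Huisken--Sinestrari estimate depend on the pinching parameter. An integral estimate suffices. The argument below is theirs \cite{HS}, with the Poincar\'e-type inequality in the form used by Langford \cite{La}; we track the constants.

\begin{lemma}\label{lem:rate}
For the flow $M_t$ of Theorem \ref{thm:main}, all sufficiently small $\epsilon>0$ and all $t<T$,
\[
\int_{M_t\cap\{\lambda_1\le-\epsilon H\}}H^{n+2}\le\exp(\epsilon^{-10}).
\]
\end{lemma}

\begin{proof}
Put $\eta=\epsilon/(\Lambda^2+3)$ and $\eta'=\eta/\log n$. The function $m(S)=\eta'\log\tr\exp(-S/\eta')$ is smooth, convex and orthogonally invariant, and $0\le m(S)+s_1\le\eta$. Set
\[
w=m(S)+\eta\,(|S|^2-\Lambda^2-2).
\]
Then $w\le C$. Where $w>0$ we have $s_1<-\eta$, and where $s_1\le-\epsilon$ we have $w\ge\eta$. Since $\partial_tS=\Delta S+2\nabla_{\nabla\log H}S$,
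\begin{equation}\label{eq:w}
\partial_tw\le\Delta w+2\langle\nabla\log H,\nabla w\rangle-2\eta|\nabla S|^2.
\end{equation}

On $\{w>0\}$, both $|s_1|$ and $s_n$ are at least $\eta$. So \eqref{eq:codazzi} gives
\begin{equation}\label{eq:kato}
|\nabla\log H|+|\nabla A|/H\le C\eta^{-1}|\nabla S|.
\end{equation}
The untraced Simons identity reads
\[
\nabla_{(i}\nabla_{j)}A_{kl}-\nabla_{(k}\nabla_{l)}A_{ij}=A_{ij}A^2_{kl}-A^2_{ij}A_{kl}=:Z_{ijkl},
\]
and on $\{w>0\}$ we have $|Z|^2\ge\lambda_1^2\lambda_n^2(\lambda_n-\lambda_1)^2\ge c\eta^2H^6$.

Let $p=\eta^{-8}$, $a=w_+^{p/2-1}|\nabla w|$ and $b=w_+^{(p-1)/2}|\nabla S|$. Pair the Simons identity with $w_+^pH^{n-2}Z$ and integrate by parts. By \eqref{eq:kato},
\[
\int w_+^pH^{n+4}\le C\int(\eta^{-4}b^2+\eta^{-3}p\,ab)H^{n+2}.
\]
Combining this with \eqref{eq:w}, \eqref{eq:kato} and $\partial_tH=\Delta H+|A|^2H$, we get
\[
\frac d{dt}\int w_+^pH^{n+2}\le\int\big(-p(p-1)a^2-2\eta pb^2+C\eta^{-3}p\,ab+C\eta^{-4}b^2\big)H^{n+2}.
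\]
The cross term is at most $p(p-1)a^2+C\eta^{-6}b^2$, while $\eta p=\eta^{-7}$. So the right side is nonpositive for small $\eta$. Hence $\int_{M_t}w_+^pH^{n+2}\le C^p$, and the integral in the statement is at most $(C/\eta)^p\le\exp(\epsilon^{-10})$.
\end{proof}

\end{document}
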